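# Separation of variables in the Gaudin model for all simple Lie algebras and all weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sklyanin's separation of variables is extended to the Gaudin model of an arbitrary simple Lie algebra, on a tensor product of Verma modules with arbitrary highest weights. The spectrum of the model and the optimal bound for the dimension of an eigenspace are found.

## 1. Introduction

Sklyanin [Sk] reduced the $\mathfrak{sl}_2$ Gaudin model to one ordinary differential equation. Mukhin, Schechtman, Tarasov and Varchenko [MSTV] found a partial analogue for $\mathfrak{sl}_3$: the leading term of an eigenfunction satisfies partial differential equations in pairs of variables, after restriction to a diagonal. They asked whether this term is a product of functions of one variable [MSTV, Section 6.8].

In this paper we separate all the variables, for every simple Lie algebra and all weights. The separated equations are ordinary, they hold without restriction to a diagonal, and their solution determines the eigenvector.

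### 1.1.

Section 2 contains the notation and the known facts that we use.

Let $\mathfrak g$ be a simple Lie algebra of rank $r$, with simple roots $\alpha_a$ and positive roots $\Delta_+$. Fix $n\ge2$, distinct numbers $z_1,\dots,z_n$ and arbitrary weights $\Lambda_1,\dots,\Lambda_n$. Set
$$F(x)=\prod_i(x-z_i),\qquad \lambda(x)=\sum_i\frac{\Lambda_i}{x-z_i}.$$
Let $M=M_{\Lambda_1}\otimes\dots\otimes M_{\Lambda_n}$ be the tensor product of Verma modules. For $\mathbf l\in\mathbb Z_{\ge0}^r$, let $M[\mathbf l]$ be its subspace of weight $\Lambda_\infty=\sum\Lambda_i-\sum l_a\alpha_a$.

The quadratic and higher Gaudin Hamiltonians generate a commutative algebra $\mathcal A$. A joint eigenvalue of $\mathcal A$ is a tuple $\chi=(\chi_1(x),\dots,\chi_r(x))$ of rational functions. Denote by $E_\chi$ the corresponding eigenspace in the space $\operatorname{Sing}M[\mathbf l]$ of singular vectors.

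Identify $M$ with $U(\mathfrak n_-)^{\otimes n}$, and map this algebra onto a commutative polynomial ring by $f_a^{(i)}\mapsto x_a^{(i)}$. Following [Sk, MSTV], introduce new variables by
$$\sum_{i=1}^n\frac{x_a^{(i)}}{x-z_i}=u_a\,\frac{\prod_{j=1}^{n-1}(x-y_a^{(j)})}{F(x)},\qquad a=1,\dots,r .$$
The image of $v\in M[\mathbf l]$ is $\prod_a u_a^{l_a}\cdot\bar v(\mathbf y)$, where $\bar v$ is a polynomial of degree at most $l_a$ in each $y_a^{(j)}$. We call $\bar v$ the *leading term* of $v$. For $\mathfrak{sl}_3$ it is the degree zero part considered in [MSTV].

### 1.2.

In Sections 3 and 4 we construct Bethe vectors for degenerate solutions of the Bethe ansatz equations. For a tuple $P=(P_1,\dots,P_r)$ of nonzero polynomials put
$$\nu_P=\lambda-\sum_a\alpha_aP_a'/P_a ,$$
and let $\chi[\nu_P]$ be its Miura transform (Section 2.2). A tuple of monic polynomials is a *Bethe tuple* if

- $\chi[\nu_P]$ has no poles outside $z_1,\dots,z_n$;
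- for every $i$, the Verma module of highest weight $\operatorname{Res}_{z_i}\nu_P$ embeds in $M_{\Lambda_i}$;
- $M_{\Lambda_\infty}$ embeds in the Verma module of highest weight $\sum\Lambda_i-\sum(\deg P_a)\alpha_a$.

A Bethe tuple is *regular* if $\deg P_a=l_a$ and $P_a(z_i)\ne0$ for all $a,i$. Multiple and common roots are allowed.

**1.2.1. Theorem.** *The space $E_\chi$ is nonzero if and only if $\chi=\chi[\nu_P]$ for a Bethe tuple $P$. For every such $P$, the space $E_\chi$ contains a vector with leading term $\prod_{a,j}P_a(y_a^{(j)})$.*

### 1.3.

Sections 5 and 6 contain the proof of our main result.

Let $V_a$ be the irreducible module over the Langlands dual algebra ${}^L\mathfrak g$ with lowest weight $-\omega_a^\vee$. Put $\mathbb V=\bigotimes_aV_a^{\otimes(n-1)}$, with one factor for each variable $y_a^{(j)}$. The lowest vector $\mathbf v$ of $\mathbb V$ generates an irreducible submodule $V$ of lowest weight $-(n-1)\rho^\vee$. By Weyl's formula, $\dim V=n^{|\Delta_+|}$.

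Let $\operatorname{Sol}_a(\chi)$ be the space of rational $V_a$-valued solutions of the equation
$$\Bigl(\frac d{dx}-\langle\lambda(x),\omega_a^\vee\rangle+p_{-1}+\sum_{k=1}^r\chi_k(x)\,p_k\Bigr)s(x)=0 .\tag{1.1}$$
The elements $p_{-1},p_k\in{}^L\mathfrak g$ are defined in Section 2.2.

**1.3.1. Theorem.** *There is a linear map $\Sigma$ from $M[\mathbf l]$ to $\mathbb V$-valued rational functions of $\mathbf y$, depending regularly on the points $z_i$ and the weights $\Lambda_i$, with the following properties.*

*(i) The lowest component of $\Sigma(v)$ is $\bar v$.*

*(ii) If $v\in E_\chi$, then $\Sigma(v)$ satisfies (1.1) in each variable $y_a^{(j)}$. Thus $\Sigma(v)\in\bigotimes_a\operatorname{Sol}_a(\chi)^{\otimes(n-1)}$.*

*(iii) For every $\chi$ and every $y\notin\{z_1,\dots,z_n\}$, the map $v\mapsto\Sigma(v)(y,\dots,y)$ embeds $E_\chi$ in $V$. In particular,*
$$\dim E_\chi\le n^{|\Delta_+|}.$$

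### 1.4.

In Section 7 we treat the two extreme cases. The first shows that the bound is optimal for all $\mathfrak g$, $n$ and $z_1,\dots,z_n$. Let $L_\mu$ denote the irreducible module of highest weight $\mu$, and $\sigma_0$ the longest element of the Weyl group.

**1.4.1. Theorem.** *Let all $\Lambda_i$ be dominant integral, and let $\chi$ be an eigenvalue of $\mathcal A$ on the singular vectors of weight $\mu$ in $\bigotimes_iL_{\Lambda_i}$. If $\Lambda_\infty=\sigma_0(\mu+\rho)-\rho$, then the embedding $E_\chi\to V$ is an isomorphism.*

Put $L=\max l_a$. Call the point $z_i$ *nonresonant* if $\langle\Lambda_i+\rho,\alpha^\vee\rangle\notin\{1,\dots,L\}$ for all $\alpha\in\Delta_+$. Call $\infty$ nonresonant if $-\langle\Lambda_\infty+\rho,\alpha^\vee\rangle\notin\{1,\dots,L\}$ for all $\alpha\in\Delta_+$.

**1.4.2. Theorem.** *Assume that at least one of the points $z_1,\dots,z_n,\infty$ is nonresonant. Then every nonzero $E_\chi$ is a line, spanned by a vector with leading term $\prod_{a,j}P_a(y_a^{(j)})$. This gives a bijection between eigenlines and Bethe tuples. The $\mathcal A$-module $(\operatorname{Sing}M[\mathbf l])^*$ is cyclic.*

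This answers the question of [MSTV], for eigenvectors of $\mathcal A$. The higher Hamiltonians are needed here, since for $n=2$ the quadratic ones act on $\operatorname{Sing}M[\mathbf l]$ by scalars. For $\mathfrak{sl}_2$ the hypothesis of the theorem is necessary and sufficient. In general, without the hypothesis, a singular eigenvector may even have zero leading term (Section 7.3). We do not compute the image of $E_\chi$ in $V$ outside the cases of Theorems 1.4.1 and 1.4.2.

### 1.5.

The closest earlier results are the following. For $\mathfrak{gl}_2$ with $\infty$ nonresonant, Theorem 1.4.2 goes back to Mukhin, Tarasov and Varchenko [MTV1]. For finite-dimensional modules, the spectrum and cyclicity were obtained by the same authors for $\mathfrak{gl}_N$, see [MTV2], and by Rybnikov for all $\mathfrak g$ [R]. We use Rybnikov's theorem. Unitarizable modules in type A are treated in [CCL]. Frenkel attached eigenvectors to degenerate opers in some cases [F3]. A separation for $\mathfrak{sl}_3$ in different variables is discussed in [Ri].

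Frenkel [F1] interpreted Sklyanin's construction through the geometric Langlands correspondence and suggested looking for a higher rank version. The form of Theorem 1.3.1 was suggested by the geometric Casselman–Shalika formula [FGV] and by the twisted Drinfeld–Sokolov reduction of [FG, Section 18] and [AF]. The count in Section 6.1 uses a variant of the Kazhdan filtration [K, GG] and resembles the multiplicity formulas of [HH].

## 2. Gaudin model and opers

### 2.1. Notation

Fix an invariant form on $\mathfrak g$ and generators $e_a,f_a$ with $(e_a,f_a)=1$. Put $h_a=[e_a,f_a]$, so that $[h_a,f_b]=-(\alpha_a,\alpha_b)f_b$. Write $\sigma\cdot\mu=\sigma(\mu+\rho)-\rho$.

The *parameters* are the points $z_i$ and the weights $\Lambda_i$. "Generic" means outside a proper closed subvariety, and "very general" means outside countably many of them. The identification $M=U(\mathfrak n_-)^{\otimes n}$ makes all operators depend regularly on the parameters.

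### 2.2. Miura transformation

We follow [DS, F2]. The Cartan subalgebra of ${}^L\mathfrak g$ is $\mathfrak h^*$. Let ${}^LG$ be the simply connected group, ${}^LN$ its upper unipotent subgroup and ${}^LB_-$ its lower Borel subgroup. Let $p_{-1},2\rho,p_1$ be a principal $\mathfrak{sl}_2$-triple. Let $p_1,\dots,p_r$ be a basis of the centralizer of $p_1$, where the height of $p_k$ is the exponent $d_k$.

For an $\mathfrak h^*$-valued function $\nu(x)$ there are a unique ${}^LN$-valued function $\gamma_\nu$ and unique functions $\chi_k[\nu]$ such that
$$\gamma_\nu\,(\partial+p_{-1}-\nu)\,\gamma_\nu^{-1}=\partial+p_{-1}+\sum_k\chi_k[\nu]\,p_k .\tag{2.1}$$
Put $\deg\nu^{(i)}=i+1$. The entries of $\gamma_\nu$ and the $\chi_k[\nu]$ are homogeneous differential polynomials in $\nu$, and $\deg\chi_k[\nu]=d_k+1$. The function $\chi_1[\nu]$ is proportional to $\frac12(\nu,\nu)-(\rho,\nu')$. The numbers $x^{d_k+1}\chi_k[\mu/x]$, as polynomials in $\mu$, generate the invariants of the shifted Weyl group action.

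Let $v_a$ be the lowest vector of $V_a$. By (2.1), the function
$$s_a^P=P_a\,\gamma_{\nu_P}v_a$$
solves (1.1) with $\chi=\chi[\nu_P]$. Its lowest component is $P_a$.

**2.2.1. Lemma.** *Let $\nu=\mu/x+\sum_{m\ge1}\nu_mx^{\pm m-1}$. Then $\nu_m$ is a polynomial in the Laurent coefficients of $\chi[\nu]$. The coefficients of this polynomial are rational in $\mu$, and are regular if $\pm\langle\mu+\rho,\alpha^\vee\rangle\notin\{1,\dots,m\}$ for all $\alpha\in\Delta_+$.*

*Proof.* By homogeneity, the coefficients of $x^{\pm m-d_k-1}$ in $\chi_k[\nu]$, $k=1,\dots,r$, form a vector $A_m(\mu)\nu_m+\dots$, where $A_m(\mu)$ is linear and the dots are polynomial in $\mu,\nu_1,\dots,\nu_{m-1}$. It suffices to show that $A_m(\mu)$ is injective.

Let $A_m(\mu)\delta=0$. Then $\delta x^{\pm m-1}$ is an infinitesimal gauge transformation:
$$X'+[p_{-1}-\mu/x,X]=\delta x^{\pm m-1},\qquad X=\sum_{\alpha>0}X_\alpha x^{\pm m-\langle\rho,\alpha^\vee\rangle},$$
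where $X_\alpha$ lies in the root space of $\alpha^\vee$. If $X\ne0$, a highest nonzero component gives $\pm m=\langle\mu+\rho,\alpha^\vee\rangle$. Hence $X=0$ and $\delta=0$. $\square$

### 2.3. Known results

Let $J$ be a finite set containing $l_a$ elements of each color $a$. Write $\alpha_j,f_j$ for the root and the generator of the color of $j$. For $K\subset J$ put
$$g_K(x)=\sum\frac{f_{j_1}\cdots f_{j_m}}{(t_{j_1}-t_{j_2})\cdots(t_{j_{m-1}}-t_{j_m})(t_{j_m}-x)},\qquad \omega_K=\sum_{K=K_1\sqcup\dots\sqcup K_n}\ \bigotimes_ig_{K_i}(z_i),$$
where the first sum is over all orderings of $K$, and $g_\emptyset=1$. The vector $\omega_J\in M[\mathbf l]$ is the canonical weight function [SV]. The Bethe ansatz equations are
$$(\lambda(t_j),\alpha_j)+b_{j,J\setminus j}=0,\qquad\text{where}\quad b_{j,K}=\sum_{k\in K}\frac{(\alpha_j,\alpha_k)}{t_k-t_j}.\tag{2.2}$$
A *solution* always has pairwise distinct coordinates, different from the $z_i$.

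**(A)** [FFR, F3]; see also [R, Section 2]. There are weight zero elements $S_k\in U(t^{-1}\mathfrak g[t^{-1}])$, homogeneous of degree $d_k+1$ in $t^{-1}$, with the following properties. Their images $S_k(x)$ under $Xt^{-m}\mapsto\sum_iX^{(i)}(x-z_i)^{-m}$ generate $\mathcal A\subset U(\mathfrak g)^{\otimes n}$ and commute with the diagonal $\mathfrak g$. The assignment $S_k(x)\mapsto\chi_k(x)$ identifies $\mathcal A$ with the algebra of polynomial functions on
$$\operatorname{Op}(z)=\{\chi:\ F^{d_k+1}\chi_k\text{ is a polynomial of degree}\le(n-1)(d_k+1)\}.$$
If $t$ is a solution of (2.2) and $P$ is the tuple with roots $t$, then $\omega_J\in E_{\chi[\nu_P]}$.

**(B)** [R, Main Corollary]. For real $z_i$ and dominant integral $\Lambda_i$, the algebra $\mathcal A$ is diagonalizable with simple spectrum on the singular vectors of $\bigotimes L_{\Lambda_i}$.

**(C)** [F2, Theorems 1, 2 and Section 3]. Let the $\Lambda_i$ be dominant integral, and let $\chi$ be an eigenvalue on the singular vectors of weight $\mu$ in $\bigotimes L_{\Lambda_i}$. Then the connection $\partial+p_{-1}+\sum\chi_kp_k$ has trivial monodromy in the adjoint group. Every horizontal flag equals $\gamma_\nu\,{}^LB_-$ for a rational function $\nu$ with $\chi[\nu]=\chi$. This function vanishes at infinity and has simple poles. Its residues have the form $\sigma_i\cdot\Lambda_i$ at $z_i$ and $\sigma'\cdot0$ elsewhere. The sum of the residues equals $\mu$ for one flag. For a generic flag, the sum equals $\sigma_0\cdot\mu$ and all $\sigma_i=1$.

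**(D)** [K]; see also [GG]. Let $\psi$ be a nondegenerate character of $\mathfrak n_-$. A $\mathfrak g$-module on which all $X-\psi(X)$, $X\in\mathfrak n_-$, act locally nilpotently is generated by their common kernel. The $N_-$-variety $\psi+\mathfrak n_-^\perp\subset\mathfrak g^*$ is the product of $N_-$ and the Kostant slice, whose coordinates have heights $d_1,\dots,d_r$.

**(E)** [BGG]. We have $M_{\mu'}\subset M_\mu$ if and only if $\mu'$ is obtained from $\mu$ by steps $\beta\mapsto\beta-m\alpha$ with $\alpha\in\Delta_+$ and $m=\langle\beta+\rho,\alpha^\vee\rangle\in\mathbb Z_{>0}$.

### 2.4. Two lemmas on Verma modules

For $y\notin\{z_1,\dots,z_n\}$ put $\psi(v)=\bar v(y,\dots,y)$. This is the character of $U(\mathfrak n_-)^{\otimes n}$ given by
$$\psi(f_a^{(i)})=(z_i-y)^{n-1}/F'(z_i).$$
Its value on the diagonal element $f_a$ is $1$.

**2.4.1. Lemma.** *The abelianization of a nonzero singular weight vector of a Verma module is a nonzero monomial. The functionals $v\mapsto\psi(wv)$, $w\in U(\mathfrak g)^{\otimes n}$, have zero common kernel in $M$.*

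*Proof.* The PBW symbol of a singular vector is an $\operatorname{ad}\mathfrak n_+$-invariant polynomial on $\mathfrak n_+$. For generic $Y\in\mathfrak n_+$ we have $[\mathfrak n_+,Y]=[\mathfrak n_+,\mathfrak n_+]$. So the symbol is a polynomial in $f_1,\dots,f_r$ alone, which proves the first claim.

The common kernel is a $U(\mathfrak g)^{\otimes n}$-submodule. If it is nonzero, it contains a tensor product of singular vectors, and $\psi$ does not vanish on such a product. $\square$

**2.4.2. Lemma.** *Let $0\ne v\in\operatorname{Sing}M[\mathbf l]$. There is $\mathbf l'\le\mathbf l$, with corresponding weight $\Lambda'_\infty$, such that $M_{\Lambda_\infty}\subset M_{\Lambda'_\infty}$ and the following holds. If $v\in\mathfrak n_-M$, then $\mathbf l'\ne\mathbf l$. If $v\in E_\chi$, then $\chi$ is an eigenvalue on $(M/\mathfrak n_-M)[\mathbf l']$.*

*Proof.* Consider the submodules generated by the spaces $M[\mathbf l']$, $\mathbf l'\le\mathbf l$, added in order of increasing height. Since $M$ is free over $U(\mathfrak n_-)$, the successive quotients are $M_{\Lambda'_\infty}\otimes(M/\mathfrak n_-M)[\mathbf l']$, with $\mathcal A$ acting on the second factor. Take the first submodule containing $v$. $\square$

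## 3. Canonical weight function

We show that, on solutions of (2.2), the poles of the weight function at $t_j=t_k$ can be removed. In this section and in Section 4.1 we allow $n=1$.

### 3.1. Generating function

Introduce commuting variables $\varepsilon_j$ with $\varepsilon_j^2=0$. Put $\varepsilon_K=\prod_{j\in K}\varepsilon_j$, $\partial_j=\varepsilon_j\,\partial/\partial\varepsilon_j$ and $g(x)=\sum_K\varepsilon_Kg_K(x)$. Write $g(x)=1-x^{-1}\sum_{K\neq\emptyset}\varepsilon_KC_K+O(x^{-2})$, and put $A_k=\sum_{K\ni k}\varepsilon_KC_K$.

**3.1.1. Lemma.** *The functions $C_K$ take values in $\mathfrak n_-$, and*
$$\partial_kg=\frac{A_k}{t_k-x}\,g,\qquad (t_j-t_k)\,C_K=\sum_{\substack{K=K'\sqcup K''\\ j\in K',\ k\in K''}}[C_{K'},C_{K''}].\tag{3.1}$$
*For $|K|\ge2$, the coefficient of $\varepsilon_K$ in $g\,e_a\,g^{-1}$ equals*
$$\sum_{j\in K\text{ of color }a}\frac{b_{j,K\setminus j}\,C_{K\setminus j}}{x-t_j}.\tag{3.2}$$

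*Proof.* By definition, $g(x)=1+\sum_j\varepsilon_jg(t_j)f_j/(t_j-x)$. Hence
$$g(x)=\tilde g_j(x)\Bigl(1+\frac{\varepsilon_jf_j}{t_j-x}\Bigr)$$
with $\tilde g_j$ regular and invertible at $t_j$. It follows that $\partial_kg\cdot g^{-1}$ has only a simple pole, at $t_k$. Comparison at infinity gives the first formula in (3.1). The second follows from $\partial_j\partial_kg=\partial_k\partial_jg$. Since $C_{\{j\}}=f_j$, induction gives $C_K\in\mathfrak n_-$.

The same factorization gives
$$ge_ag^{-1}=e_a+\sum_{j\text{ of color }a}\frac{\varepsilon_j\,(gh_ag^{-1})(t_j)}{x-t_j}.$$
Finally, $[h_a,g]=-\sum_k(\alpha_a,\alpha_k)\partial_kg$, so $gh_ag^{-1}=h_a+\sum_k(\alpha_a,\alpha_k)A_k/(t_k-x)$. This proves (3.2). $\square$

By (3.1), the element $g$ is group-like, and for any $k\in K$
$$\omega_K=\sum_{k\in K'\subset K}\Bigl(\sum_i\frac{C_{K'}^{(i)}}{t_k-z_i}\Bigr)\omega_{K\setminus K'} .\tag{3.3}$$
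Let $P$ be the monic tuple with roots $t$. By (3.3), the vector
$$\hat\omega=(-1)^{(n-1)|J|}\prod_jF(t_j)\cdot\omega_J$$
has leading term $\prod_{a,j}P_a(y_a^{(j)})$.

### 3.2. Elementary functions

Let $\Bbbk$ be the ring of regular functions of pairwise distinct $z_1,\dots,z_n,y$. Put
$$\theta=\frac1{x-y},\qquad\eta=\frac{(x-y)^{n-1}}{F(x)},\qquad\mathcal V=\eta\,\Bbbk[\theta],\qquad\eta_K=\prod_{k\in K}\eta(t_k).$$
By (3.3), $\psi(\omega_K)=\eta_K$. The module $\mathcal V$ is spanned by the functions $1/(x-z_i)$ and the positive powers of $\theta$. So the divided difference of an element of $\mathcal V$ lies in $\mathcal V\otimes\mathcal V$.

An *elementary function* on $K$ is a product $\prod_{i=1}^m\zeta_i(t_{k_i})\,(X_i,C_{K_i})$, where $K=K_1\sqcup\dots\sqcup K_m$, $k_i\in K_i$, $\zeta_i\in\mathcal V$, and the $X_i\in\mathfrak n_+$ are root vectors. Its *excess* is $|K|-m$. By (3.1), changing the base points $k_i$ changes the function by a combination of elementary functions of smaller excess.

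Grade the symmetric algebra $\mathcal S=S_\Bbbk(\mathfrak n_+\otimes\mathcal V)$ by giving $X\otimes\zeta$ excess $\operatorname{ht}X-1$. For a monomial $T=\prod_{i=1}^mX_i\otimes\zeta_i$ put
$$Y_K(X,\zeta)=\frac{(X,C_K)}{|K|}\sum_{k\in K}\zeta(t_k),\qquad T_K=\sum_{K=K_1\sqcup\dots\sqcup K_m}\prod_iY_{K_i}(X_i,\zeta_i),\qquad\langle T\rangle=\sum_{K\subset J}\frac{T_K}{\eta_K},$$
with all $K_i$ nonempty.

The average of an elementary function over color-preserving permutations is a multiple of the corresponding $T_K$, up to smaller excess. By induction, every symmetric combination of elementary functions of excess at most $q$ equals $T_K$ for some $T\in\mathcal S$ of excess at most $q$. This $T$ has the weight of $K$, and does not depend on the ambient set $J$.

Fix a color $a$ and $\xi=\theta^i$, $i\ge0$. For $|K|\ge2$ put
$$Z_K(X,\zeta)=\sum_{j\in K\text{ of color }a}\xi(t_j)\,b_{j,K\setminus j}\,Y_{K\setminus j}(X,\zeta).$$

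**3.2.1. Lemma.** *We have $Z_K(X,\zeta)\equiv Y_K([X,e_a],\xi\zeta)$ modulo elementary functions with at least two blocks.*

*Proof.* Let $D_K(\phi)$ be the sum (3.2) with $1/(x-t_j)$ replaced by $\phi(t_j)$. Then
$$(|K|-1)\,Z_K(X,\zeta)=\Bigl(X,\ \sum_{k\in K}\zeta(t_k)D_K(\xi)-D_K(\xi\zeta)\Bigr).\tag{3.4}$$
Fix $k\in K$. The function $E=ge_ag^{-1}$ satisfies $\partial_jE=[E,A_j]/(x-t_j)$ for all $j$. Iterating, and starting with $j=k$, we write (3.2) as $[e_a,C_K]/(x-t_k)$ plus terms
$$\frac{[\dots[e_a,C_{K_1}],\dots,C_{K_m}]}{(x-t_{k_1})\cdots(x-t_{k_m})},\qquad m\ge2,\quad k_i\in K_i,\quad k_m=k .$$
Now put $x=z_i$, or take a Taylor coefficient at $x=y$, or take the coefficient of $1/x$ at infinity. For $\phi\in\mathcal V$ and for $\phi=1$, we find that $D_K(\phi)$ is $\phi(t_k)[e_a,C_K]$ plus terms with at least two blocks and scalar factors in $\mathcal V$. These factors are positive powers of $\theta$ if $\phi$ is one, and there are no such terms if $\phi=1$.

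Since $\theta\mathcal V\subset\mathcal V$, both $\zeta(t_k)D_K(\xi)$ and $D_K(\xi\zeta)$ are congruent to $(\xi\zeta)(t_k)[e_a,C_K]$. Substitute this in (3.4). $\square$

Put $e=\sum_be_b$. Let $\mathcal D_{a,\xi}:\mathcal S\to\mathcal S$ be the sum of the derivation $X\otimes\zeta\mapsto[X,e_a]\otimes\xi\zeta$ and of multiplication by $[e,e_a]\otimes\xi\eta$. It raises the excess by one.

**3.2.2. Lemma.** *The images of the operators $\mathcal D_{a,\xi}$ span the part of $\mathcal S$ of positive excess.*

*Proof.* After division by $\eta$, this is a statement about $S(\mathfrak n_+[\theta])$ over $\mathbb C$. Regard that space as the distributions on $\mathfrak n_+[\theta]$ supported at $e$. Then $\mathcal D_{a,\xi}$ is the transpose of the vector field $Y\mapsto[Y,e_a\xi]$.

The span of the images is graded by excess and by $\theta$-degree. A functional which kills it and is concentrated in $\theta$-degree $m$ is a formal function on $\mathfrak n_+[\theta]/\theta^{m+1}$ at $e$. The elements $e_a\xi$ generate $\mathfrak n_+[\theta]$, so this function is killed by all fields $Y\mapsto[Y,X]$. These fields take values in $[\mathfrak n_+,\mathfrak n_+][\theta]$ and span that space at $Y=e$. Hence the function depends only on the simple root coordinates, that is, the functional vanishes in positive excess. $\square$

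### 3.3. Removal of poles

For $i\ge0$, let $\pi_{a,i}$ be the sum of $\theta(t_j)^i$ over all $j$ of color $a$.

Fix $J$ and $y$, and consider a sequence of data of the following kind. The parameters converge, and the limits of the $z_i$ are distinct and differ from $y$. The numbers $\theta(t_j)$ are bounded. The point $t$ solves (2.2) with $\lambda$ replaced by $\lambda+\delta$, where $\delta=\sum_{i=1}^{|J|}\delta_i\theta^i$ and $\delta_i\to0$.

**3.3.1. Proposition.** *For every $w\in U(\mathfrak g)^{\otimes n}\otimes\Bbbk$ there is a polynomial $U_w$ over $\Bbbk$ in the $\Lambda_i$ and the $\pi_{a,i}$, independent of $J$, such that along every such sequence*
$$\frac{\psi(w\,\omega_J)}{\psi(\omega_J)}-U_w\to0 .$$

*Proof.* The dual of $M$ is the algebra of formal functions on $N_-^n$. Each copy of $\mathfrak g$ acts on it by first order differential operators with polynomial coefficients, and $\psi$ is the exponential of a polynomial. So $\psi\circ w=\varphi\,\psi$, where $\varphi$ is a polynomial function with coefficients in $\Bbbk[\Lambda]$. Since $g$ is group-like,
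$$\psi(w\,\omega_J)/\psi(\omega_J)=\sum_K\varphi(\omega_K)/\eta_K .$$
By (3.3), this equals $\langle T\rangle$ for some $T\in\mathcal S[\Lambda]$ independent of $J$.

We prove the assertion for every $\langle T\rangle$, by induction on the excess. In excess zero, $\langle T\rangle$ is a sum of products $\prod\theta(t_{j_s})^{i_s}$ over distinct indices of given colors. This is a universal polynomial in the $\pi_{a,i}$.

By Lemma 3.2.2, it remains to treat $\mathcal D_{a,\xi}T$, where $T$ is a monomial of excess $q-1$. Multiply the $j$-th equation by $\xi(t_j)T_K/\eta_{K\cup j}$, and sum over all $j$ of color $a$ and all $K\not\ni j$. Split $b_{j,J\setminus j}=b_{j,K}+\sum_{k\notin K\cup j}b_{j,\{k\}}$. There are three contributions.

- The term with $\lambda+\delta$ gives $\langle(e_a\otimes\xi\,(\lambda+\delta,\alpha_a))\,T\rangle$, of excess $q-1$.
- The term $b_{j,K}$ replaces one factor $Y(X_i,\zeta_i)$ by $Z(X_i,\zeta_i)$.
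- The term $b_{j,\{k\}}$ adjoins the block $\{j,k\}$ with the factor $Z_{\{j,k\}}(e,\eta)$.

By Lemma 3.2.1, we obtain
$$\langle\mathcal D_{a,\xi}T\rangle=\langle T'\rangle-\sum_i(\delta_i,\alpha_a)\,\langle(e_a\otimes\xi\theta^i)\,T\rangle ,$$
where $T'\in\mathcal S[\Lambda]$ has excess less than $q$ and does not depend on $J$. By induction, the brackets in the last sum are bounded, so that sum tends to zero. $\square$

## 4. Bethe vectors and the spectrum

### 4.1. Limits of Bethe vectors

Call a monic tuple $P$ of degrees $\mathbf l$ *approximable* if its roots are limits of solutions of (2.2) with $\lambda$ replaced by $\lambda'+\delta$. Here $\lambda'$ corresponds to parameters tending to the given ones, and $\delta$ is holomorphic and tends to zero uniformly in a fixed neighborhood of the roots of $P$.

Only the values $\delta(t_j)$ enter the equations. By Hermite's integral formula for interpolation, we may therefore replace $\delta$ by any of the following, with coefficients tending to zero:

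- a polynomial of degree less than $|J|$;
- a sum $\sum_{i=1}^{|J|}\delta_i\theta^i$;
- a sum $\sum_{i=n+1}^{n+N}\Lambda_i/(x-z_i)$ with $N\ge|J|$.

Here $y$ and the new points $z_i$ are fixed away from the roots of $P$ and from the old points.

**4.1.1. Proposition.** *If $P$ is approximable, then the vectors $\hat\omega$ converge to a vector $\Psi(P)\in E_{\chi[\nu_P]}$ with leading term $\prod_{a,j}P_a(y_a^{(j)})$. If $y$ is not a root of $P$, then*
$$\psi(w\,\Psi(P))=U_w\prod_aP_a(y)^{n-1}.\tag{4.1}$$

*Proof.* By Lemma 2.4.1, finitely many functionals $\psi\circ w$ form a coordinate system on $M[\mathbf l]$ for all parameters close to the given ones. So Proposition 3.3.1 gives the convergence and (4.1).

With the third choice of $\delta$, we have exact solutions for a model with $n+N$ points. By (A) and the convergence just proved, their Bethe vectors tend to a singular eigenvector $\tilde\Psi\in M\otimes M_0^{\otimes N}$ with eigenvalue $\chi[\nu_P]$. Let $\operatorname{pr}$ be the counit in the last $N$ factors. On $M\otimes M_0^{\otimes N}$ it commutes with $\mathfrak g$ and with the $S_k(x)$. By the definition of $\hat\omega$,
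$$\operatorname{pr}\tilde\Psi=\prod_{a,\ i>n}P_a(z_i)\cdot\Psi(P).\tag{4.2}$$
Hence $\Psi(P)\in E_{\chi[\nu_P]}$. $\square$

**4.1.2. Lemma.** *Every regular Bethe tuple is approximable.*

*Proof.* Take a small disc about a root of $P_1\cdots P_r$. The right side of (2.1), for $\nu=\nu_P$, is holomorphic there. Let $G(x)\in{}^LG$ be a fundamental solution. For $c\in{}^LG$, let $\tau_a(x,c)$ be the lowest component of $G(x)cv_a$.

The Gauss decomposition $G(x)c\in{}^LN\cdot{}^LB_-$ shows that $\nu_c=-\sum_a\alpha_a\tau_a'/\tau_a$ satisfies $\chi[\nu_c]=\chi[\nu_P]$. Moreover, $\nu_{c_0}=\nu_P$ if $G(x)c_0=\gamma_{\nu_P}(x)$ at one point.

The lowest matrix coefficients of the $V_a$ are distinct irreducible functions on ${}^LG$, and $(x,c)\mapsto G(x)c$ is a submersion. So $\prod_a\tau_a$ defines a reduced hypersurface. Hence, for generic $c$ near $c_0$, its zeros $t_j$ in the disc are simple.

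Do this in all the discs, letting $c\to c_0$. Then $\nu_c=\lambda+\delta-\sum_j\alpha_j/(x-t_j)$, where $\delta$ is holomorphic and tends to zero. The vanishing of the residue of $\chi_1[\nu_c]$ at $t_j$ is equation (2.2) for $\lambda+\delta$. $\square$

### 4.2. Generic parameters

**4.2.1. Proposition.** *For generic parameters, the vectors $\Psi(P)$ of regular Bethe tuples span $(M/\mathfrak n_-M)[\mathbf l]$. Consequently, for very general parameters, $M$ is spanned by the vectors $X\Psi(P)$, where $X\in U(\mathfrak n_-)$ is homogeneous and $P$ is a regular Bethe tuple of any degrees.*

*Proof.* Being a regular Bethe tuple is a locally closed algebraic condition, and $\Psi(P)$ is algebraic by (4.1). So the parameters with the stated property form a constructible set. It suffices to show that this set is Zariski dense.

Take real $z_i$ and integral $\Lambda_i$ with all $\langle\Lambda_i,\alpha_a^\vee\rangle\ge|J|$. Then $M$ and $\bigotimes L_{\Lambda_i}$ agree in degrees at most $\mathbf l$. By (B), the space $\operatorname{Sing}M[\mathbf l]\cong(M/\mathfrak n_-M)[\mathbf l]$ is a sum of lines $E_\chi$. By (C), each of these $\chi$ equals $\chi[\nu_P]$ for a monic tuple of degrees $\mathbf l$. Since $\Lambda_i-\sigma_i\cdot\Lambda_i\le\sum l_a\alpha_a$, all $\sigma_i$ equal $1$. So $P$ is regular, and $\Psi(P)$ spans $E_\chi$. $\square$

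### 4.3. Proof of Theorem 1.2.1

Let $P$ be a Bethe tuple. Remove all its roots at $z_1,\dots,z_n$. The result $P^\circ$ is a regular Bethe tuple, of its own degrees, for the weights $\operatorname{Res}_{z_i}\nu_P$. Map $\Psi(P^\circ)$ to $M$ by the embeddings of Verma modules. Then apply the element of $U(\mathfrak n_-)$ that produces a singular vector of weight $\Lambda_\infty$.

By Lemma 2.4.1, these operations multiply the abelianization by nonzero monomials in the $x_a^{(i)}$ and the $u_a$. Since $x_a^{(i)}$ is proportional to $u_a\prod_j(y_a^{(j)}-z_i)$, we obtain a vector of $E_\chi$ with the required leading term, up to a nonzero factor.

Conversely, let $E_\chi\neq0$, and take $\mathbf l'$ from Lemma 2.4.2. Approach the given parameters by generic ones. By Proposition 4.2.1 and the continuity of joint spectra, there are regular Bethe tuples $P^m$ of degrees $\mathbf l'$ with $\chi[\nu_{P^m}]\to\chi$. We may assume that their roots converge in $\mathbb P^1$. Let $P$ be the monic tuple formed by the finite limits. Then $\chi=\chi[\nu_P]$, and it remains to check the embeddings.

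Consider the roots that tend to $z_i$, and let $\beta$ be the sum of their $\alpha_j$. In a fixed disc about $z_i$, the other roots and the other marked points contribute a uniformly bounded holomorphic function to $\nu_{P^m}$. Substitute $x=z_i^m+c_mx'$, where $c_m\to0$ so slowly that the chosen roots still tend to $x'=0$. The holomorphic contribution is multiplied by $c_m$.

Apply Lemma 4.1.2 to each $P^m$, take the perturbations polynomial in $x'$, and pass to a diagonal sequence. We see that the tuple of weight $\beta$ with all roots at $0$ is approximable for the one-point model with weight $\Lambda_i$. By Proposition 4.1.1, $M_{\Lambda_i-\beta}\subset M_{\Lambda_i}$.

In a coordinate $\tilde x=1/(x-x_0)$, equations (2.2) keep their form, with $\lambda\,dx$ replaced by $\lambda\,dx+(\sum l_a'\alpha_a-2\rho)\,d\tilde x/\tilde x$. The residue of this form at $\tilde x=0$ is $-\Lambda'_\infty-2\rho$. The same argument, applied to the roots tending to infinity, gives $M_{-\Lambda'_\infty-\beta-2\rho}\subset M_{-\Lambda'_\infty-2\rho}$. By (E), $M_{\Lambda_\infty}\subset M_{\Lambda'_\infty}\subset M_{\Lambda'_\infty+\beta}$. $\square$

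## 5. Separated equations

### 5.1. Construction of $\Sigma$

Fix $i\le n$. By Lemma 2.2.1, for a regular Bethe tuple the Laurent coefficients of $s_a^P(x)/P_a(z_i)$ at $z_i$ are polynomials in the Laurent coefficients of $\chi[\nu_P]$. These polynomials do not depend on the degrees of $P$. Substituting $S_k$ for $\chi_k$, we get a formal Laurent series $R_a^i(x)$ with coefficients in $V_a\otimes\mathcal A$. Each coefficient is regular in the parameters outside finitely many hyperplanes $\langle\Lambda_i+\rho,\alpha^\vee\rangle=m$. Put
$$\ell_i(v)=\bar v(z_i,\dots,z_i),\qquad\Sigma^i(v)=\ell_i\Bigl(\bigotimes_{a,j}R_a^i(y_a^{(j)})\,v\Bigr).\tag{5.1}$$

For very general parameters and $v=X\Psi(P)\in M[\mathbf l]$, the series $\Sigma^i(v)$ is the expansion of
$$\psi(X)\bigotimes_{a,j}s_a^P(y_a^{(j)}).\tag{5.2}$$
The rational function $s_a^P$ solves (1.1), so it has no poles outside $z_1,\dots,z_n$. By the homogeneity of $\gamma_\nu$, the orders of its poles are bounded in terms of $\mathfrak g$, and it is $O(x^{l_a})$ at infinity. So the functions (5.2) lie in a finite-dimensional space of rational functions with a fixed denominator $\prod F(y_a^{(j)})^h$. An element of this space is recovered from finitely many Laurent coefficients at $z_i$, by linear formulas regular in $z_1,\dots,z_n$.

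By Proposition 4.2.1, all the $\Sigma^i$ are therefore expansions of a single map $\Sigma$, which is rational in the parameters. Its polar divisor consists of hyperplanes involving $\Lambda_1$ only. It also consists of hyperplanes involving $\Lambda_2$ only. Hence it is empty, and $\Sigma$ is regular for all parameters.

The following three statements hold for the vectors $X\Psi(P)$, by (5.2).

- The lowest component of $\Sigma(v)$ is $\bar v$.
- The vector $\Sigma(v)(y,\dots,y)$ lies in $V$.
- For $x=y_a^{(j)}$, with ${}^L\mathfrak g$ acting in the corresponding factor,
$$\bigl(\partial_x-\langle\lambda(x),\omega_a^\vee\rangle+p_{-1}\bigr)\Sigma(v)+\sum_kp_k\,\Sigma(S_k(x)v)=0 .$$

They are linear in $v$ and closed in the parameters, so they hold for all $v$ and all parameters. This proves Theorem 1.3.1, except for the injectivity in (iii).

### 5.2. The equation on the diagonal

The second order equation of [MSTV] extends in the same way. Let $H_i$ be the quadratic Gaudin Hamiltonians. Fix $j$ and write $\partial_a=\partial/\partial y_a^{(j)}$. For every $v\in M[\mathbf l]$, on the set $y_1^{(j)}=\dots=y_r^{(j)}=x$ we have
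$$\Bigl(\frac12\sum_{a,b}(\alpha_a,\alpha_b)\partial_a\partial_b-\sum_a(\lambda(x),\alpha_a)\partial_a+\sum_{i\ne k}\frac{(\Lambda_i,\Lambda_k)}{(x-z_i)(z_i-z_k)}\Bigr)\bar v=\sum_i\frac{\overline{H_iv}}{x-z_i}.$$
Indeed, for $v=X\Psi(P)$ this is the partial fraction expansion of $\frac12(\nu_P,\nu_P)-(\rho,\nu_P')$, whose residue at $z_i$ is the eigenvalue of $H_i$ [FFR]. For $\mathfrak{sl}_3$ we recover, up to signs, [MSTV, Theorem 6.5.4].

### 5.3. The image of a Bethe vector

**5.3.1. Lemma.** *For all parameters and every regular Bethe tuple,*
$$\Sigma(\Psi(P))=\bigotimes_{a,j}s_a^P(y_a^{(j)}).$$

*Proof.* If one of the weights is very general, this follows from (5.1). In the proof of Proposition 4.1.1 take $N>|J|$. Then one of the small extra weights may be chosen very general. Passing to the limit, we get the formula for $\tilde\Psi$.

For $v\in M\otimes M_0^{\otimes N}$, the polynomial $\overline{\operatorname{pr}v}$ is obtained from $\bar v$ by setting the $N$ extra variables of each color equal to $z_{n+1},\dots,z_{n+N}$. The function $\Sigma(\operatorname{pr}v)$ is obtained from $\Sigma(v)$ by the same substitution, after taking lowest components in the extra factors. For very general $\Lambda_1$ this follows from (5.1) and Theorem 1.3.1(i), because $\operatorname{pr}$ intertwines the series $R_a^1$ of the two models. By continuity it holds for all $\Lambda_1$. Now apply (4.2). $\square$

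## 6. Recovering the eigenvector

### 6.1. Whittaker vectors

Let $\mathcal W'$ be the quotient of $U(\mathfrak g)^{\otimes n}\otimes\Bbbk$ by the right ideal generated by the elements $f_a^{(i)}-\psi(f_a^{(i)})$. The functional $\psi\circ w$ depends only on the class of $w$ in $\mathcal W'$. Put
$$\mathcal W=\{w\in\mathcal W':\ wf_a=w\text{ for the diagonal elements }f_1,\dots,f_r\}.$$
Let $\mathcal O$ be the ring of regular functions of triples $(z,y,\chi)$ with $\chi\in\operatorname{Op}(z)$. It is the polynomial ring over $\Bbbk$ in the Taylor coefficients $\chi_{k,m}$ of $\chi_k$ at $y$, where $0\le m\le(n-1)(d_k+1)$. It acts on $\mathcal W$ by right multiplication by the corresponding coefficients of $S_k(x)$.

**6.1.1. Lemma.** *The rank of $\mathcal W$ over $\mathcal O$ is at most $n^{|\Delta_+|}$.*

*Proof.* We work over the fraction field of $\Bbbk$. The Lie algebra $\mathfrak g^{\oplus n}$ is the direct sum of the spaces $\mathfrak g\theta^m$, $1\le m\le n$, where $X\theta^m=\sum_i\theta(z_i)^mX^{(i)}$. By the residue theorem, $\psi(f_a\theta^m)=0$ for $m<n$, and $\psi(f_a\theta^n)=-1/F(y)$.

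Fix $\kappa>0$, and filter the enveloping algebra by
$$\deg X\theta^m=m+n\operatorname{ht}X+\kappa\,(1+\operatorname{ht}X).$$
Commutators lower the degree by at least $\kappa$, and $\deg f_a\theta^n=0$. By the PBW theorem, $\operatorname{gr}\mathcal W'$ is the algebra of functions on
$$(\mathfrak n_-^\perp)^{n-1}\times(\psi_0+\mathfrak n_-^\perp),$$
where $\psi_0$ is a nondegenerate character.

The space $\mathcal W$ is the common kernel of the operators $\operatorname{ad}f_a$, which are homogeneous. So $\operatorname{gr}\mathcal W$ consists of $N_-$-invariant functions. The heights occurring in $\mathfrak b_+$ are $0,1,\dots,d_k$ for $k=1,\dots,r$. By (D), the invariants form a polynomial ring whose generators have, for each $k$, the degrees
$$ni+m+\kappa(i+1)\quad(0\le i\le d_k,\ 1\le m\le n-1)\qquad\text{and}\qquad(n+\kappa)(d_k+1).\tag{6.1}$$
By (A), the generator $\chi_{k,m}$ of $\mathcal O$ raises the degree by at most
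$$d_k+1+m+\kappa(d_k+1),\qquad0\le m\le(n-1)(d_k+1).\tag{6.2}$$
The two lists have the same length.

A polynomial ring with generators of degrees $D_1,\dots,D_N$ has asymptotically $d^N/(N!\,D_1\cdots D_N)$ monomials of degree at most $d$. So the rank of $\mathcal W$ is at most the product of the numbers (6.2) divided by the product of the numbers (6.1). As $\kappa\to0$, the two products for a given $k$ tend to
$$\frac{(n(d_k+1))!}{d_k!}\qquad\text{and}\qquad\frac{(n(d_k+1))!}{n^{d_k}\,d_k!}.$$
It remains to use $\sum d_k=|\Delta_+|$. $\square$

### 6.2. Density of Bethe tuples

Let $\mathcal B$ be the variety of tuples $(z,\Lambda_1,\dots,\Lambda_n,\mu,\chi)$, where $\chi\in\operatorname{Op}(z)$ has the same leading Laurent coefficients as $\chi[\Lambda_i/(x-z_i)]$ at each $z_i$, and as $\chi[\mu/x]$ at infinity. Since $n\ge2$, this is an affine bundle over the space of $(z,\Lambda,\mu)$, so it is irreducible. It is finite and surjective over the space of pairs $(z,\chi)$.

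A regular Bethe tuple of any degrees gives a point $b_P\in\mathcal B$, with $\mu=\Lambda_\infty$ and $\chi=\chi[\nu_P]$.

**6.2.1. Lemma.** *The points of $\mathcal B$ at which $\partial+p_{-1}+\sum\chi_kp_k$ has Zariski dense monodromy are Zariski dense in $\mathcal B$. The triples $(b_P,y,\gamma_{\nu_P}(y))$ are Zariski dense in $\mathcal B\times\mathbb C\times{}^LN$.*

*Proof.* Fix $z$. Let $\chi^0=(\chi^0_1,0,\dots,0)$ correspond to the hypergeometric equation with zero exponent differences at $z_1,z_2,\infty$. In the adjoint group, its monodromy is dense in the principal $PGL_2$, and its local monodromy at $z_1$ is regular unipotent.

Let $\chi\to\chi^0$, with very general leading coefficients at $z_1$. Then the local monodromy $u$ of $\chi$ at $z_1$ generates a dense subgroup of a maximal torus. So the Lie algebra of the closure of the monodromy group contains the $r$-dimensional space $\ker(\operatorname{Ad}u-1)$. Any limit of these Lie algebras in a Grassmannian contains the centralizer of a nilpotent element of the principal $\mathfrak{sl}_2$, and is invariant under that $\mathfrak{sl}_2$. Hence it is all of ${}^L\mathfrak g$. So all such $\chi$ close to $\chi^0$ have dense monodromy, which proves the first claim.

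Suppose that a regular function of $(z,\chi)$ vanishes at all the points $b_P$. By Proposition 4.2.1, for very general $z$ the corresponding element of $\mathcal A\subset U(\mathfrak g)^{\otimes n}$ kills $M$ for very general weights. So this element is zero, and the function is zero by (A). By finiteness and irreducibility, the points $b_P$ are dense in $\mathcal B$.

Let $\mathcal Z$ be the closure of the triples in $\mathcal B\times\mathbb C\times{}^LG/{}^LB_-$, over the set where $y\ne z_i$. The flag variety is complete, so all fibers of $\mathcal Z$ over pairs $(b,y)$ are nonempty. The flag $\gamma_{\nu_P}(y)\,{}^LB_-$ is horizontal, so $\mathcal Z$ is invariant under parallel transport in $y$. Wherever the monodromy is dense, the fiber is therefore the whole flag variety. Now use the first claim. $\square$

### 6.3. Inversion formula

For $c=\sum c_i\otimes\phi_i\in\mathcal O\otimes V^*$, write
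$$\langle c,\Sigma\rangle(v)=\sum_i\phi_i\bigl(\Sigma(c_iv)(y,\dots,y)\bigr),$$
where $c_i$ acts through $\mathcal A$.

**6.3.1. Proposition.** *For every $w\in\mathcal W$ there is $c_w\in\mathcal O\otimes V^*$ such that*
$$\psi(wv)=\langle c_w,\Sigma\rangle(v)\tag{6.3}$$
*for all parameters and all $v\in M$.*

*Proof.* Equation (2.1) expresses $\nu$ and $\gamma_\nu'$ polynomially through $\gamma_\nu$ and $\chi$. So all derivatives of $\nu_P$ at $y$ are regular functions of $(b_P,y,\gamma_{\nu_P}(y))$. The same then holds for $\pi_{a,i}$ with $i\ge1$, and it holds for $\pi_{a,0}=\langle\sum\Lambda_i-\mu,\omega_a^\vee\rangle$. Thus $U_w$ becomes a regular function of $(b,y,\gamma)\in\mathcal B\times\mathbb C\times{}^LN$, $y\ne z_i$.

Put $w_0=1$ and
$$w_{m+1}=\partial_yw_m-(n-1)\sum_i\frac{(\rho^\vee)^{(i)}}{y-z_i}\,w_m .$$
Since $\partial_y\psi(f_a^{(i)})=(n-1)\psi(f_a^{(i)})/(y-z_i)$, this operation preserves the right ideal defining $\mathcal W'$. It commutes with right multiplication by $f_a$. Hence $w_m\in\mathcal W$. The same formula for $\partial_y\psi$ gives
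$$\psi(w_mv)=\bigl(\partial_y-(n-1)\langle\lambda(y),\rho^\vee\rangle\bigr)^m\,\bar v(y,\dots,y).$$

Let $c_0\in V^*$ be the functional taking the lowest component, and put
$$c_{m+1}=\partial_yc_m-c_m\circ\Bigl(p_{-1}+\sum_k\chi_k(y)p_k\Bigr).$$
We have $\bigotimes_{a,j}s_a^P(y)=\prod_aP_a(y)^{n-1}\gamma_{\nu_P}(y)\mathbf v$. So (1.1) gives
$$\psi(w_m\Psi(P))=\prod_aP_a(y)^{n-1}\,\langle c_m,\gamma_{\nu_P}(y)\mathbf v\rangle .\tag{6.4}$$
Let $R=\dim V$. When the monodromy is dense, the connection in $V$ is irreducible. So $c_0,\dots,c_{R-1}$ are linearly independent over $\mathcal O$.

By Lemma 6.1.1, there is a nontrivial relation $w\,q=\sum_{m<R}w_mq_m$ with $q,q_m\in\mathcal O$. Evaluate it on the vectors $\Psi(P)$. By (4.1), (6.4) and Lemma 6.2.1,
$$q\,U_w=\sum_{m<R}q_m\,\langle c_m,\gamma\mathbf v\rangle$$
identically. Since ${}^LN\mathbf v$ spans $V$, the independence of the $c_m$ forces $q\ne0$. So $U_w=\langle c_w,\gamma\mathbf v\rangle$, where $c_w=q^{-1}\sum q_mc_m$.

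The function $U_w$ is regular, so the coefficients of $c_w$ are regular functions of $(b,y)$. They are thus integral over $\mathcal O$ and lie in its fraction field. Hence they lie in $\mathcal O$.

By (5.2), formula (6.3) holds for $v=\Psi(P)$ and very general parameters. Replacing $v$ by $Xv$, $X\in U(\mathfrak n_-)$, multiplies both sides by $\psi(X)$. By Proposition 4.2.1 and continuity, (6.3) always holds. $\square$

### 6.4. End of the proof of Theorem 1.3.1

Let $v\in E_\chi$ and $\Sigma(v)(y,\dots,y)=0$. The ring $\mathcal O$ acts on $v$ by scalars, so (6.3) gives $\psi(wv)=0$ for all $w\in\mathcal W$.

Since $v$ is singular, $U(\mathfrak g)v=U(\mathfrak n_-)v$ for the diagonal action. Hence $\psi(wXv)=0$ for all $w\in\mathcal W$ and $X\in U(\mathfrak g)$.

For $X$ in the diagonal $\mathfrak n_-$, right multiplication by $X-\psi(X)$ acts on $\mathcal W'$ as $-\operatorname{ad}X$, which is locally nilpotent. By (D), $\mathcal W'=\mathcal W\cdot U(\mathfrak g)$. So $\psi(wv)=0$ for all $w\in U(\mathfrak g)^{\otimes n}$, and $v=0$ by Lemma 2.4.1. $\square$

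## 7. On the eigenspaces

### 7.1. Proof of Theorem 1.4.1

By (C), a generic horizontal flag gives a regular Bethe tuple $P$ of degrees $\mathbf l$ with eigenvalue $\chi$. By Lemma 5.3.1, the image of $\Psi(P)$ in $V$ is a nonzero multiple of $\gamma_{\nu_P}(y)\mathbf v$. The elements $\gamma_{\nu_P}(y)$ fill a dense subset of ${}^LN$, so these vectors span $V$. $\square$

### 7.2. Proof of Theorem 1.4.2

Fix one of the $n+1$ points, and let $\Omega$ be the open set of parameters for which it is nonresonant. Put
$$d=\dim U(\mathfrak n_-)^{\otimes(n-1)}[\mathbf l]=\dim(M/\mathfrak n_-M)[\mathbf l].$$

We first show that $\dim\operatorname{Sing}M[\mathbf l]\le d$ on $\Omega$. If the point is $\infty$, then $\operatorname{Sing}M[\mathbf l]\cap\mathfrak n_-M=0$ by Lemma 2.4.2 and (E). If the point is $z_i$, consider a component of a singular vector whose degree in the $i$-th factor is minimal. It is singular in that factor, so this degree is zero by (E). Hence the projection to degree zero in the $i$-th factor is injective on $\operatorname{Sing}M[\mathbf l]$.

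The opposite inequality follows from Proposition 4.2.1 and semicontinuity. So the spaces $\operatorname{Sing}M[\mathbf l]$ form a vector bundle over $\Omega$, generically spanned by the vectors $\Psi(P)$.

Lemma 2.2.1, with $m\le L$, gives polynomials $Q_a(x)\in\mathcal A[x]$ of degree at most $l_a$, regular on $\Omega$, with the following normalization.

- If the point is $z_i$, then $Q_a(z_i)=1$ and $Q_a$ acts on $\Psi(P)$ by $P_a/P_a(z_i)$. Put $\ell=\ell_i$.
- If the point is $\infty$, then $Q_a$ is monic and acts on $\Psi(P)$ by $P_a$. Let $\ell(v)$ be the coefficient of $\prod(y_a^{(j)})^{l_a}$ in $\bar v$.

For large $h$, the function $B_a(P;x)=(FP_1\cdots P_r)^hs_a^P$ is polynomial in $x$, in the parameters and in the coefficients of $P$. The identity
$$\Sigma\Bigl(\prod_{a,j}(FQ_1\cdots Q_r)(y_a^{(j)})^h\,v\Bigr)=\ell\Bigl(\bigotimes_{a,j}B_a(Q;y_a^{(j)})\,v\Bigr)$$
holds for $v=\Psi(P)$, and hence on the whole bundle.

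Let $E_\chi\ne0$, and let $P_a$ be the eigenvalue of $Q_a$ on $E_\chi$. It is nonzero by the normalization. The identity gives
$$\Sigma(v)=\ell(v)\bigotimes_{a,j}s_a^P(y_a^{(j)}),\qquad v\in E_\chi .$$
By Theorem 1.3.1(iii), $\ell$ is injective on $E_\chi$. So $E_\chi$ is a line, and $\bar v=\ell(v)\prod P_a(y_a^{(j)})$. The bijection with Bethe tuples now follows from Theorem 1.2.1.

Finally, $\ker\ell$ contains no eigenvector, and hence no nonzero $\mathcal A$-invariant subspace. So $\ell$ generates the dual module. $\square$

### 7.3. Comments on Theorem 1.4.2

**7.3.1.** Let $\mathfrak g=\mathfrak{sl}_2$, and let all $n+1$ points be resonant. Then the numbers $m_i=\langle\Lambda_i,\alpha^\vee\rangle$ and $m_\infty=-\langle\Lambda_\infty,\alpha^\vee\rangle-2$ lie in $\{0,\dots,l_1-1\}$, and their sum is $2l_1-2$. By the Clebsch–Gordan rule, $L_{m_\infty}$ occurs in $\bigotimes L_{m_i}$. Theorem 1.4.1 gives an eigenspace of dimension $n$. So for $\mathfrak{sl}_2$ the hypothesis of Theorem 1.4.2 is also necessary.

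**7.3.2.** In Theorem 1.3.1(iii), the vector-valued function $\Sigma(v)$ cannot be replaced by the leading term. Take $\mathfrak g=\mathfrak{sl}_6$, $n=2$, $\Lambda_1=\Lambda_2=0$ and $\mathbf l=(5,8,9,8,5)$, so that $\Lambda_\infty=-2\rho$. By Theorem 1.4.1, there is an eigenspace of dimension $2^{15}=32768$. The leading terms lie in a space of dimension $6\cdot9\cdot10\cdot9\cdot6=29160$. Hence some nonzero singular eigenvector has zero leading term.
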